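\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{deflem}[theorem]{Definition and Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\renewenvironment{proof}{{\bf Proof:}}{\mbox{}\hfill $\Box$}
\newcommand{\Av}{{\rm Av}}

\title{Hochschild and cyclic cohomology of $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We prove that the bounded Hochschild cohomology of any $C^*$-algebra with coefficients in its dual vanishes in all positive degrees, so that its Banach cyclic cohomology is given by its bounded traces.
\end{abstract}

\section{Introduction}

Connes' cyclic cohomology \cite{Co2} can be defined for a Banach algebra by means of bounded cochains. The resulting groups may be very large: for $\ell^1(\Gamma)$ they contain the bounded cohomology of $\Gamma$. For a $C^*$-algebra $A$, by contrast, they are expected to contain nothing but traces. This expectation is the usual reason for passing to smooth subalgebras or to local cyclic cohomology. It amounts to the vanishing of the Hochschild groups $H^n(A,A^*)$ for $n\geq 1$.

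Three cases are classical. Haagerup \cite{Ha} proved the vanishing for $n=1$. For nuclear algebras it holds in all degrees, because these are exactly the amenable ones \cite{Co1}, \cite{Ha}. Christensen and Sinclair \cite{CS} proved it for algebras without bounded traces. This leaves the non-nuclear algebras with a trace in degrees $n\geq 2$. As far as we know the problem has remained open for them, even for $n=2$ and the reduced $C^*$-algebra of a free group.

The difficulty is easy to describe. In higher degrees one obtains a primitive of a cocycle either by averaging over an amenable group of unitaries, or by a swindle with isometries having orthogonal ranges. A non-nuclear algebra with a trace admits neither device. Moreover a bounded cochain need not be completely bounded, so that one has no control over its amplifications to large matrices.

Our construction has a parallel in Puschnigg's calculation of the local cyclic homology of $\ell^1(\Gamma)$ for $CAT(0)$-groups \cite{Pu2}, which builds on \cite{Pu1}. He resolves the algebra $\mathbb C$ by a ``standard algebra'', whose non-zero endomorphisms form an affine space. The vertices of a chain can therefore be moved by an explicit affine homotopy, and he moves them along geodesics. We work with a similar standard resolution of a $C^*$-algebra. The vertices are now unitaries, and they are moved along the paths of a random walk. This leads to our main result:

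\begin{theorem}
Let $A$ be a $C^*$-algebra and let $Tr(A)$ be the space of bounded traces on $A$. Then
$$
H^n(A,A^*)\,=\,0\quad\text{for all }n\geq 1,
\eqno(1.1)
$$
and the Banach cyclic cohomology of $A$ is given by
$$
HC^{2k}(A)\,\simeq\,Tr(A),\qquad HC^{2k+1}(A)\,=\,0,\qquad k\geq 0.
\eqno(1.2)
$$
\end{theorem}

The proof applies to other coefficients as well.

\begin{theorem}
Let $A$ be a $C^*$-algebra. Then $H^n(A,X)=0$ for all $n\geq 1$ if $X$ is
\begin{itemize}
\item[a)] the dual of a $C^*$-algebra $N$, or the predual of a von Neumann algebra $N$,
\item[b)] a dual Banach $A$-bimodule with the Radon-Nikod\'ym property, for example a reflexive one,
\item[c)] a finite von Neumann algebra $N$.
\end{itemize}
In a) and c) the algebra $A$ acts through an arbitrary $*$-homomorphism $A\to N$.
\end{theorem}

Let us explain the method. Adjoin a unit to $A$ and call the result $B$. The free bimodule $B\otimes B$, with the product $\xi*\xi'=m(\xi)\xi'$, where $m$ is the multiplication of $B$, is our standard algebra. A Hochschild $n$-cocycle is a bimodule map $\Phi$ on the algebraic differential forms of degree $n$ over $B$. For a unitary matrix $W$ over $B$ of the fixed size $n+1$ we consider
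$$
f(W)\,=\,\Phi\left((dW\cdot W^*)^n\right).
\eqno(1.3)
$$
This is a bounded function of $W$. Suppose that $W$ is a long product and that one of its factors is varied. We show that the variation of $f(W)$ reproduces the values of $\Phi$ up to a coboundary. The primitive of this coboundary depends on the other factors, but its norm is bounded independently of their number. If on the other hand the factors are chosen at random, a late factor has almost no influence on a bounded function of the product. So $\Phi$ is a limit of coboundaries with uniformly bounded primitives.

Thus martingale convergence has a role comparable to that played in \cite{Pu2} by the convexity of the distance function. The argument breaks down for $\ell^1(\Gamma)$, as it must, because long products of unitary matrices are not bounded there.

Several ingredients have predecessors. The use of a matrix entry to single out one ordering of a product goes back to Loday and Quillen \cite{LQ}. The probabilistic step is a form of the double ergodicity with coefficients of Burger-Monod \cite{BM} and Kaimanovich \cite{Ka}, which Das and Peterson \cite{DP} carried over to finite von Neumann algebras. Bader, Gelander and Monod \cite{BGM} reproved Haagerup's theorem by exploiting the projection of a bidual onto an $L$-summand, and we use a projection of the same kind.

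For $A=N$, part c) of Theorem 1.2 is the conjecture of Kadison and Ringrose for finite von Neumann algebras (see \cite{SS}). To our knowledge a proof of that conjecture, also based on random walks on the unitary group, has been announced in the collection \cite{OA}. We have not consulted it and do not rely on it, and we claim no priority for that case.

Section 2 introduces the standard resolution and translates the problem into an extension problem for bimodule maps. Section 3 constructs the operators which move the vertices and proves the algebraic identity behind (1.3). Section 4 sets up the random walk. The theorems are deduced in Section 5, which ends with a remark on the limits of the method.

\section{The standard resolution}

\begin{definition}
Let $A$ be a Banach algebra and let $X$ be a Banach $A$-bimodule. The {\bf Hochschild cohomology} $H^*(A,X)$ is the cohomology of the complex of bounded multilinear maps $\varphi:A^n\to X$ with differential
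$$
\begin{array}{rcl}
\delta\varphi(a_1,\ldots,a_{n+1}) & = & a_1\varphi(a_2,\ldots,a_{n+1})+\sum_{i=1}^n(-1)^i\varphi(a_1,\ldots,a_ia_{i+1},\ldots,a_{n+1})\\[1mm]
& & +\,(-1)^{n+1}\varphi(a_1,\ldots,a_n)a_{n+1}.
\end{array}
\eqno(2.1)
$$
A {\bf dual bimodule} is the dual $X=E^*$ of a Banach bimodule $E$, with $(axb)(y)=x(bya)$.
\end{definition}

From now on $A$ is a $C^*$-algebra and $B=A\oplus{\mathbb C}1$. A new unit is adjoined even if $A$ already has one. Every Banach $A$-bimodule is a unital $B$-bimodule. After passing to the equivalent norm $\sup\{\|ayb\|,\ \|a\|,\|b\|\leq 1\}$ we may and will assume that $B$ acts contractively.

A cochain on $A$ extends uniquely to a {\bf normalized} cochain on $B$, i.e.\ one which vanishes whenever an argument equals 1. The extension commutes with $\delta$ and multiplies the norm of an $n$-cochain by at most $2^n$.

\begin{definition}
Let $T^n=B^{\otimes(n+1)}$ be the algebraic tensor power, equipped with the projective norm. The product
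$$
(x_0\otimes\ldots\otimes x_p)(y_0\otimes\ldots\otimes y_q)\,=\,x_0\otimes\ldots\otimes x_py_0\otimes\ldots\otimes y_q
\eqno(2.2)
$$
turns $\bigoplus_nT^n$ into a graded algebra with $T^0=B$. Put $e=1\otimes 1$ and $da=ae-ea$ for $a\in B$. The space of {\bf differential forms} $\Omega^n\subset T^n$ is the linear span of the elements $a_0da_1\ldots da_n$.
\end{definition}

One has $x_0\otimes\ldots\otimes x_n=x_0ex_1\ldots ex_n$, and the norms are submultiplicative. By the Leibniz rule $\Omega^n$ is a $B$-bimodule, it is spanned by the elements $da_1\ldots da_na_{n+1}$, and $\Omega^p\Omega^q\subset\Omega^{p+q}$. For $1\leq k\leq n$ let $m_k:T^n\to T^{n-1}$ be the map which deletes the $k$-th letter $e$, i.e.\ which multiplies $x_{k-1}$ and $x_k$. For $n=1$ we write $m=m_1$.

We call $T^1$, with the auxiliary product $\xi*\xi'=m(\xi)\xi'$, the {\bf standard algebra} of $B$. It is free as a bimodule, and $m:T^1\to B$ is a surjective homomorphism whose kernel has square zero. Each element $\theta$ of the affine space $m^{-1}(1)$ defines an endomorphism
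$$
\rho_\theta:\,T^1\to T^1,\qquad xey\,\mapsto\,x\theta y,
\eqno(2.3)
$$
which covers the identity of $B$. This is the analogue of \cite{Pu2}, Lemma 3.2. Only the affine structure will be used below, and all products are taken in the sense of (2.2).

\begin{lemma}
Let $n\geq 1$.
\begin{itemize}
\item[a)] $\Omega^n=\bigcap_{k=1}^n{\rm Ker}(m_k)$.
\item[b)] For $1\leq l\leq n$ there is a bimodule map $\Pi_l:T^n\to T^n$ of norm at most $2^{n-1}$ which is the identity on $\Omega^n$ and satisfies $m_k\circ\Pi_l=0$ for all $k\neq l$.
\end{itemize}
\end{lemma}

\begin{proof}
Define $\pi,\pi':T^p\to\Omega^p$ on $x=x_0ex_1\ldots ex_p$ by
$$
\pi(x)\,=\,x_0(ex_1-x_1e)\ldots(ex_p-x_pe),\qquad
\pi'(x)\,=\,dx_0\ldots dx_{p-1}\,x_p.
\eqno(2.4)
$$
In the expansion of $\pi(x)$ one term equals $x$. For any other term let $k$ be the least index for which $x_ke$ has been selected. This term involves $x_{k-1}$ and $x_k$ only through their product, so that it factors through $m_k$. Hence $\pi$ is the identity on $\bigcap{\rm Ker}(m_k)$, and by symmetry so is $\pi'$. As $m(da)=0$, one also has $\Omega^p\subset\bigcap{\rm Ker}(m_k)$. This proves a).

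The map $\alpha\otimes\alpha'\mapsto\alpha e\alpha'$ identifies $T^{l-1}\otimes T^{n-l}$ with $T^n$. Put
$$
\Pi_l(\alpha e\alpha')\,=\,\pi(\alpha)\,e\,\pi'(\alpha').
\eqno(2.5)
$$
This is a bimodule map because $\pi$ is left linear and $\pi'$ is right linear. Its norm is at most $2^{l-1}2^{n-l}$. It projects onto $\Omega^{l-1}e\,\Omega^{n-l}$, which contains $\Omega^n$ and is annihilated by $m_k$ for $k\neq l$.
\end{proof}

The next lemma is the well known description of Hochschild cocycles by differential forms \cite{CQ}, with bounds added.

\begin{lemma}
Let $\varphi:B^n\to X$, $n\geq 1$, be a bounded normalized cocycle.
\begin{itemize}
\item[a)] There is a bimodule map $\Phi:\Omega^n\to X$ with $\|\Phi\|\leq\|\varphi\|$ and
$$
\Phi(da_1\ldots da_n)\,=\,\varphi(a_1,\ldots,a_n).
\eqno(2.6)
$$
\item[b)] If $\Phi$ extends to a bounded bimodule map $\Psi:T^n\to X$, then $\varphi=\delta\psi$ for a cochain $\psi$ with $\|\psi\|\leq 2^{n-1}\|\Psi\|$.
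\end{itemize}
\end{lemma}

\begin{proof}
a) Let $\Phi$ be the restriction to $\Omega^n$ of the left linear map
$$
x_0ex_1\ldots ex_n\,\mapsto\,(-1)^nx_0\varphi(x_1,\ldots,x_n).
$$
Every term other than $x$ in the expansion (2.4) of $\pi(x)$ has the entry 1 in one of the positions $1,\ldots,n$, namely at the largest $k$ for which $x_ke$ has been selected. As $\varphi$ is normalized and $\pi(x)=(-1)^nx_0dx_1\ldots dx_n$, this gives (2.6). The Leibniz rule implies
$$
a_1da_2\ldots da_{p+1}+\sum_{i=1}^p(-1)^ida_1\ldots d(a_ia_{i+1})\ldots da_{p+1}\,=\,(-1)^pda_1\ldots da_p\,a_{p+1}.
\eqno(2.7)
$$
Apply $\Phi$ to this identity for $p=n$ and compare with $\delta\varphi=0$. It follows that $\Phi$ is right linear.

b) Put $\psi(a_1,\ldots,a_{n-1})=(-1)^{n-1}\Psi(da_1\ldots da_{n-1}e)$. By (2.7) for $p=n-1$,
$$
\delta\psi(a_1,\ldots,a_n)\,=\,\Psi\left(da_1\ldots da_{n-1}(a_ne-ea_n)\right)\,=\,\varphi(a_1,\ldots,a_n).
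$$
\end{proof}

\begin{deflem}
Let ${\mathcal U}$ be the unitary group of $B$. The {\bf vertex} attached to $u\in{\mathcal U}$ is $\langle u\rangle=ueu^*\in T^1$. For $g=(g_1,\ldots,g_n)\in{\mathcal U}^n$ put
$$
\xi_g\,=\,(\langle g_1\rangle-e)\ldots(\langle g_n\rangle-e).
\eqno(2.8)
$$
These elements generate $\Omega^n$ as a right $B$-module.
\end{deflem}

\begin{proof}
One has $du=(\langle u\rangle-e)u$, and ${\mathcal U}$ spans $B$. This settles the case $n=1$. The general case follows, because the identity
$$
u(\langle v\rangle-e)\,=\,\left((\langle uv\rangle-e)-(\langle u\rangle-e)\right)u
$$
allows one to move all coefficients to the right.
\end{proof}

We use the same notation for a unitary matrix $W$ over $B$. Thus $\langle W\rangle$ is the matrix over $T^1$ with entries $\sum_lW_{il}\,e\,(W^*)_{lk}$. One has
$$
V\langle W\rangle V^*\,=\,\langle VW\rangle,
\eqno(2.9)
$$
and the entries of $\langle W\rangle-\langle W'\rangle$ lie in ${\rm Ker}(m)=\Omega^1$.

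\section{The tilting operators}

We fix a degree $n\geq 1$ and put $C_n=n!\,4^n(n+2)^n$.

\subsection{Moving the vertices}

\begin{definition}
An $n\times n$-matrix $\theta=(\theta_{ik})$ over $T^1$ is {\bf admissible} if $m(\theta_{ik})=\delta_{ik}$ and $\|\theta_{ik}\|\leq n+1$ for all $i,k$. Its {\bf tilting operator} is the bimodule map $R_\theta:T^n\to T^n$ given by
$$
R_\theta(x_0ex_1\ldots ex_n)\,=\,\sum_{k}\,x_{k_0}\,\theta_{k_0+1,k_1}\,x_{k_1}\,\theta_{k_1+1,k_2}\,x_{k_2}\ldots\theta_{k_{n-1}+1,k_n}\,x_{k_n}.
\eqno(3.1)
$$
The sum runs over the permutations $k=(k_0,\ldots,k_n)$ of $\{0,\ldots,n\}$ with $k_0=0$ and $k_n=n$.
\end{definition}

For diagonal $\theta$ only the identity permutation contributes, and $R_\theta$ is the tensor product over $B$ of the endomorphisms (2.3). In this case the following lemma is the counterpart of the affine homotopy formula of \cite{Pu2}, Lemma 3.3. We will need the off-diagonal entries too.

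\begin{lemma}
For every admissible $\theta$ there is a bimodule map $H_\theta:T^n\to\Omega^n$ with $\|H_\theta\|\leq C_n$ such that
$$
R_\theta(\xi)\,=\,\xi+H_\theta(\xi)\qquad\text{for all }\xi\in\Omega^n.
\eqno(3.2)
$$
\end{lemma}

\begin{proof}
Write $\theta_{ik}=\delta_{ik}e+\beta_{ik}$. Then $m(\beta_{ik})=0$ and $\|\beta_{ik}\|\leq n+2$. Expanding (3.1) yields
$$
R_\theta\,=\,\sum_{(k,J)}R_{k,J},\qquad J\subset\{s\in\{1,\ldots,n\},\ k_s=k_{s-1}+1\}.
\eqno(3.3)
$$
Here $R_{k,J}$ is obtained from the $k$-th summand of (3.1) by replacing $\theta_{k_{s-1}+1,k_s}$ by $e$ for $s\in J$, and by $\beta_{k_{s-1}+1,k_s}$ for $s\notin J$. Each $R_{k,J}$ is a bimodule map of norm at most $(n+2)^n$. If $J=\{1,\ldots,n\}$, then $k$ is the identity permutation and $R_{k,J}=id$.

For any other pair let $s_0$ be the least index not in $J$ and put $l=k_{s_0}$. We claim that $R_{k,J}\circ\Pi_l$ takes values in $\Omega^n$. If $s\notin J$, then $m_s\circ R_{k,J}=0$, because $m$ annihilates the entries of $\beta$. If $s\in J$, then $m_s\circ R_{k,J}$ involves $x_{k_s-1}$ and $x_{k_s}$ only through their product. It therefore factors through $m_{k_s}$, and $m_{k_s}\circ\Pi_l=0$ since $k_s\neq l$. The claim follows from 2.3 a).

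Let $H_\theta$ be the sum of the maps $R_{k,J}\circ\Pi_l$ over these pairs. There are at most $(n-1)!\,2^n$ of them, so that $\|H_\theta\|\leq C_n$. Equation (3.2) holds because each $\Pi_l$ is the identity on $\Omega^n$.
\end{proof}

\subsection{The local identity}

We now work with matrices of size $n+1$, indexed by $0,\ldots,n$. Let $b_0,\ldots,b_n$ be the canonical basis of ${\mathbb C}^{n+1}$ and put
$$
v_j\,=\,\frac{1}{\sqrt 2}(b_{j-1}+b_j),\qquad p_j\,=\,v_jv_j^*\in M_{n+1}({\mathbb C}),\qquad 1\leq j\leq n.
\eqno(3.4)
$$
One has $v_j^*v_j=1$, $v_j^*v_{j+1}=\frac12$, and $v_i^*v_j=0$ for $|i-j|\geq 2$. In particular the projections $p_j$ with indices of a given parity are pairwise orthogonal.

Let $\mu_3$ be the group of cube roots of unity. For $g\in{\mathcal U}^n$, $\epsilon\in\{0,1\}^n$ and $\zeta\in\mu_3^n$ put $h_j=\zeta_jg_j^{\epsilon_j}$, and define unitary matrices over $B$ by
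$$
D_+(g,\epsilon,\zeta)=1+\sum_{j\text{ odd}}(h_j-1)p_j,\qquad
D_-(g,\epsilon,\zeta)=1+\sum_{j\text{ even}}(h_j-1)p_j.
\eqno(3.5)
$$
We also put
$$
w(\epsilon)\,=\,(-1)^{\lfloor n/2\rfloor}\,4^n\prod_{j=1}^n(-1)^{1-\epsilon_j}.
\eqno(3.6)
$$

Given any two unitary matrices $Y_+,Y_-\in M_{n+1}(B)$, define $\theta=\theta(Y_+,Y_-)$ by
$$
\theta_{ik}\,=\,\begin{cases}
v_i^*\langle Y_+\rangle v_k & \text{if $i$ and $k$ are odd,}\\
v_i^*\langle Y_-\rangle v_k & \text{if $i$ and $k$ are even,}\\
0 & \text{otherwise.}
\end{cases}
\eqno(3.7)
$$
This matrix is admissible. Indeed $v_i^*v_k=\delta_{ik}$ for indices of equal parity, and
$$
v_i^*\langle Y\rangle v_k\,=\,\sum_{l=0}^n(v_i^*Yb_l)\,e\,(b_l^*Y^*v_k)
$$
is a sum of $n+1$ elementary tensors of norm at most one.

\begin{prop}
Let $Y_\pm\in M_{n+1}(B)$ be unitary, let $\theta=\theta(Y_+,Y_-)$ and let $g\in{\mathcal U}^n$. Then, with $D_\pm=D_\pm(g,\epsilon,\zeta)$,
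$$
\frac{1}{6^n}\sum_{\epsilon,\zeta}\,w(\epsilon)\,\Bigl(\bigl(\langle D_+Y_+\rangle-\langle D_-Y_-\rangle\bigr)^n\Bigr)_{0n}\,=\,\xi_g+H_\theta(\xi_g).
\eqno(3.8)
$$
\end{prop}

\begin{proof}
Write $D_\pm=q_\pm+\sum h_jp_j$, where $j$ runs over the odd, respectively even, indices and $q_\pm$ is a scalar projection. Expand the $n$-th power of
$$
D_+\langle Y_+\rangle D_+^*-D_-\langle Y_-\rangle D_-^*.
$$
Each monomial is a product of $n$ factors $\pm L\langle Y_\pm\rangle L'$, where $L$ is $q_\pm$ or some $h_jp_j$, and $L'$ is $q_\pm$ or some $h_j^*p_j$. Let $\alpha_j$ and $\alpha'_j$ be the numbers of occurrences of $h_j$ and of $h_j^*$ in the monomial.

The weighted sum over $\epsilon_j$ annihilates the monomial if $\alpha_j+\alpha'_j=0$. The sum over $\zeta_j$ annihilates it unless $\alpha_j\equiv\alpha'_j$ mod 3. A surviving monomial thus satisfies $\alpha_j+\alpha'_j\geq 2$ for all $j$. As $\sum_j(\alpha_j+\alpha'_j)\leq 2n$, it follows that $\alpha_j=\alpha'_j=1$ for all $j$ and that no $q_\pm$ occurs. Such a monomial does not depend on $\zeta$, and exactly $\lfloor n/2\rfloor$ of its factors carry a minus sign.

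The sum of the $(0,n)$-entries of these monomials is therefore $(-1)^{\lfloor n/2\rfloor}$ times
$$
\sum_{i,k}\,(b_0^*v_{i_1})\,(v_{k_n}^*b_n)\prod_{s=1}^{n-1}(v_{k_s}^*v_{i_{s+1}})\,\cdot\,
(h_{i_1}\theta_{i_1k_1}h_{k_1}^*)\ldots(h_{i_n}\theta_{i_nk_n}h_{k_n}^*).
\eqno(3.9)
$$
Here $(i_1,\ldots,i_n)$ and $(k_1,\ldots,k_n)$ run over all permutations of $\{1,\ldots,n\}$. The parity condition on $i_s$ and $k_s$ is taken care of by (3.7).

The scalar coefficient in (3.9) vanishes unless $i_1=1$, $k_n=n$ and $i_{s+1}-k_s\leq 1$ for all $s<n$. The first two conditions give
$$
\sum_{s=1}^{n-1}(i_{s+1}-k_s)\,=\,(2+\ldots+n)-(1+\ldots+(n-1))\,=\,n-1.
$$
Hence $i_{s+1}=k_s+1$ for all $s<n$, and the coefficient equals $2^{-n}$. Since
$$
\langle h_1\rangle\ldots\langle h_n\rangle\,=\,h_1\,e\,(h_1^*h_2)\,e\ldots e\,(h_{n-1}^*h_n)\,e\,h_n^*,
$$
a comparison with (3.1) shows that (3.9) equals
$$
2^{-n}R_\theta(\langle h_1\rangle\ldots\langle h_n\rangle)\,=\,2^{-n}R_\theta(\langle g_1^{\epsilon_1}\rangle\ldots\langle g_n^{\epsilon_n}\rangle).
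$$
The sum over $\zeta$ contributes a factor $3^n$, and the weighted sum over $\epsilon$ replaces each $\langle g_j^{\epsilon_j}\rangle$ by $\langle g_j\rangle-e$. So the left hand side of (3.8) is
$$
6^{-n}\,3^n\,4^n\,2^{-n}\,R_\theta(\xi_g)\,=\,R_\theta(\xi_g),
$$
and the assertion follows from 3.2.
\end{proof}

\section{The random walk}

In this section $X=E^*$ is a dual bimodule, $\Phi:\Omega^n\to X$ is a bounded bimodule map, and $\Lambda\subset{\mathcal U}^n$ is a non-empty finite set.

\subsection{The path space}

\begin{definition}
\begin{itemize}
\item[a)] Put $S=\Lambda\times\{0,1\}^n\times\mu_3^n$. The {\bf path space} is the compact space $\Sigma=S^{\mathbb N}$ with coordinates $s_1,s_2,\ldots$ It carries the product ${\mathbb P}$ of the uniform probability measures on $S$.
\item[b)] Define locally constant functions on $\Sigma$, with values in the unitary matrices over $B$, by $W_0=1$ and
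$$
W_t\,=\,W_{t-1}\,D_-(s_t)^*D_+(s_t),\qquad U_t\,=\,D_-(s_t)W_{t-1}^*,\qquad t\geq 1.
\eqno(4.1)
$$
\item[c)] Put ${\mathcal M}(X)=C(\Sigma,E)^*$. A locally constant function $F:\Sigma\to X$ is identified with the functional $y\mapsto\int F(\sigma)(y(\sigma))\,d{\mathbb P}(\sigma)$. Let ${\mathcal L}(X)\subset{\mathcal M}(X)$ be the norm closure of the space of these functions.
\end{itemize}
\end{definition}

The space ${\mathcal M}(X)$ is a dual bimodule over the algebra of locally constant $B$-valued functions on $\Sigma$. Restriction to the constant functions $E\subset C(\Sigma,E)$ is a contractive $B$-bimodule map
$$
I:\,{\mathcal M}(X)\,\longrightarrow\,X,
\eqno(4.2)
$$
which is the identity on constant $X$-valued functions. The symmetric group of $S$ acts on ${\mathcal M}(X)$ through the $t$-th coordinate of $\Sigma$. Let $\Av_t$ be the average of this action. On functions it is the mean over the variable $s_t$.

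For $g\in\Lambda$ let $w_{t,g}$ be the function on $\Sigma$ which equals $|\Lambda|\,w(\epsilon)$ if $s_t$ is of the form $(g,\epsilon,\zeta)$, and which vanishes otherwise. Define
$$
Q_{t,g}:\,M_{n+1}({\mathcal M}(X))\,\longrightarrow\,{\mathcal M}(X),\qquad
Q_{t,g}(F)\,=\,\Av_t\left(w_{t,g}\cdot(U_tFU_t^*)_{0n}\right).
\eqno(4.3)
$$
These operators are weak$^*$-continuous, and their norms are bounded independently of $t$.

\begin{lemma}
If $F\in M_{n+1}({\mathcal L}(X))$, then $\lim_{t\to\infty}\|Q_{t,g}(F)\|=0$ for all $g\in\Lambda$.
\end{lemma}

\begin{proof}
By uniform boundedness we may assume that $F$ is locally constant. For large $t$ it does not depend on $s_t$. Consider the involution of $\Sigma$ which changes only the entry $\epsilon_1$ of $s_t$. It leaves $U_t$ fixed, since $D_-$ involves only even indices, and it changes the sign of $w_{t,g}$. Hence $Q_{t,g}(F)=0$.
\end{proof}

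\begin{prop}
There exist a matrix $f\in M_{n+1}({\mathcal M}(X))$, a constant $c$, and bimodule maps $\Psi_t:T^n\to{\mathcal M}(X)$, $t\geq 1$, of norm at most $C_n\|\Phi\|$, such that
$$
|f_{ik}(y)|\,\leq\,c\int\|y(\sigma)\|\,d{\mathbb P}(\sigma)\qquad\text{for all }y\in C(\Sigma,E),
\eqno(4.4)
$$
and
$$
Q_{t,g}(f)\,=\,\Phi(\xi_g)+\Psi_t(\xi_g)\qquad\text{for all }t\geq 1,\ g\in\Lambda.
\eqno(4.5)
$$
\end{prop}

\begin{proof}
For $r\geq 1$ consider the locally constant function
$$
f_r\,=\,\Phi\left((\langle W_r\rangle-\langle 1\rangle)^n\right):\ \Sigma\,\longrightarrow\,M_{n+1}(X),
\eqno(4.6)
$$
where $\Phi$ is applied entrywise. The entries of $\langle W_r\rangle-\langle 1\rangle$ lie in $\Omega^1$ and have norm at most $n+2$. So the entries of $f_r$ are bounded pointwise by $c=(n+1)^{n-1}(n+2)^n\|\Phi\|$.

Let $t\leq r$ and put $Y_+=W_t^*W_r$ and $Y_-=W_{t-1}^*$. The matrix $Y_+$ depends only on $s_{t+1},\ldots,s_r$, and $Y_-$ depends only on $s_1,\ldots,s_{t-1}$. By (4.1),
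$$
U_tW_r\,=\,D_+(s_t)Y_+,\qquad U_t\,=\,D_-(s_t)Y_-.
$$
As $\Phi$ is a bimodule map, (2.9) gives
$$
U_tf_rU_t^*\,=\,\Phi\Bigl(\bigl(\langle D_+(s_t)Y_+\rangle-\langle D_-(s_t)Y_-\rangle\bigr)^n\Bigr).
\eqno(4.7)
$$
Multiply the $(0,n)$-entry by $w_{t,g}$ and take the mean over $s_t$, keeping the other coordinates fixed. Since $|S|=6^n|\Lambda|$, Proposition 3.3 yields
$$
Q_{t,g}(f_r)\,=\,\Phi(\xi_g)+\Psi_{t,r}(\xi_g),\qquad \Psi_{t,r}\,=\,\Phi\circ H_{\theta(Y_+,Y_-)}.
\eqno(4.8)
$$
Here $\Psi_{t,r}$ is a bimodule map from $T^n$ to the locally constant $X$-valued functions on $\Sigma$. By 3.2 its norm, as a map to ${\mathcal M}(X)$, is at most $C_n\|\Phi\|$.

Fix a free ultrafilter on ${\mathbb N}$. Let $f$ and $\Psi_t(x)$, $x\in T^n$, be the weak$^*$-limits of $f_r$ and $\Psi_{t,r}(x)$ as $r$ runs along this ultrafilter. Then (4.4) is clear, and (4.5) follows from (4.8) by the weak$^*$-continuity of $Q_{t,g}$.
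\end{proof}

\subsection{The basic projection}

The entries of $f$ need not belong to ${\mathcal L}(X)$, so that 4.2 does not apply to $f$ directly. There are two situations in which this can be remedied.

\begin{lemma}
If $X=E^*$ has the Radon-Nikod\'ym property, then every element of ${\mathcal M}(X)$ which satisfies an estimate of the form (4.4) lies in ${\mathcal L}(X)$.
\end{lemma}

\begin{proof}
Such an element extends to a bounded functional on $L^1({\mathbb P},E)$. The Radon-Nikod\'ym property implies $L^1({\mathbb P},E)^*=L^\infty({\mathbb P},X)$, see \cite{DU}, IV.1. The natural map $L^1({\mathbb P},X)\to{\mathcal M}(X)$ is contractive, and the locally constant functions are dense in $L^1({\mathbb P},X)$.
\end{proof}

For the next lemma we recall the following fact (\cite{Ta}, III.2.7). If ${\mathcal N}$ is a $C^*$-algebra, then every norm closed ${\mathcal N}$-subbimodule of ${\mathcal N}^*$ equals $z\cdot{\mathcal N}^*$ for a unique central projection $z\in{\mathcal N}^{**}$.

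\begin{lemma}
Let $E=N$ be a $C^*$-algebra on which $A$ acts through a $*$-homomorphism $A\to N$. Then there is a contractive projection
$$
P:\,{\mathcal M}(X)\,\longrightarrow\,{\mathcal L}(X)
\eqno(4.9)
$$
which is a $B$-bimodule map and which, applied entrywise, commutes with all the operators $Q_{t,g}$.
\end{lemma}

\begin{proof}
The space ${\mathcal M}(X)$ is the dual of the $C^*$-algebra ${\mathcal N}=C(\Sigma,N)$. Its closed subspace ${\mathcal L}(X)$ is stable under left and right multiplication by locally constant $N$-valued functions, and hence by all of ${\mathcal N}$. So ${\mathcal L}(X)=z\cdot{\mathcal N}^*$ for a unique central projection $z\in{\mathcal N}^{**}$. Let $P$ be multiplication by $z$.

The locally constant $B$-valued functions, in particular the scalar ones, act as multipliers of ${\mathcal N}$, and thus as elements of ${\mathcal N}^{**}$. They commute with $z$. A permutation of $S$, acting on the $t$-th coordinate, induces an automorphism of ${\mathcal N}$ which preserves ${\mathcal L}(X)$. By uniqueness it fixes $z$. Therefore $P$ commutes with $\Av_t$, and so with $Q_{t,g}$.
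\end{proof}

\section{Hochschild and cyclic cohomology}

\subsection{The Hochschild groups}

By a {\bf normal map} $E^*\to E'^*$ of dual bimodules we mean the adjoint of a bounded bimodule map $E'\to E$.

\begin{theorem}
Let $A$ be a $C^*$-algebra and let $X=E^*$ be a dual bimodule on which $B$ acts contractively. Suppose that
\begin{itemize}
\item[(A)] $E$ is a $C^*$-algebra on which $A$ acts through a $*$-homomorphism $A\to E$, or
\item[(B)] the normal maps from $X$ to dual bimodules with the Radon-Nikod\'ym property separate the points of $X$.
\end{itemize}
Then every bounded cocycle $\varphi:A^n\to X$, $n\geq 1$, is of the form $\varphi=\delta\psi$ with
$$
\|\psi\|\,\leq\,4^nC_n\,\|\varphi\|.
\eqno(5.1)
$$
\end{theorem}

\begin{proof}
Extend $\varphi$ to a normalized cocycle on $B$, and let $\Phi:\Omega^n\to X$ be the bimodule map of 2.4. Thus $\|\Phi\|\leq 2^n\|\varphi\|$. Let ${\mathcal K}$ be the set of bimodule maps $T^n\to X$ of norm at most $C_n\|\Phi\|$. It is compact for the topology of pointwise weak$^*$-convergence.\\
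{\bf Step 1:}\\
Let $\Lambda\subset{\mathcal U}^n$ be finite and non-empty. We claim that the closed subset
$$
{\mathcal K}_\Lambda\,=\,\{\Psi\in{\mathcal K},\ \Psi(\xi_g)=\Phi(\xi_g)\text{ for all }g\in\Lambda\}
\eqno(5.2)
$$
is not empty. Let $f$ and $\Psi_t$ be as in 4.3.

In case (A) put $\Psi'_t=-I\circ P\circ\Psi_t\in{\mathcal K}$. Apply $I\circ P$ to (4.5). As $P$ fixes constant functions, Lemma 4.5 gives
$$
\Phi(\xi_g)-\Psi'_t(\xi_g)\,=\,I\left(Q_{t,g}(Pf)\right),\qquad g\in\Lambda.
\eqno(5.3)
$$
By 4.2 the right hand side tends to zero as $t\to\infty$. So every cluster point of the sequence $(\Psi'_t)$ lies in ${\mathcal K}_\Lambda$.

In case (B) put $\Psi'_t=-I\circ\Psi_t\in{\mathcal K}$, and let $\Psi$ be a cluster point of this sequence. Let $j:X\to X'$ be a normal map to a dual bimodule with the Radon-Nikod\'ym property. It induces a map $j:{\mathcal M}(X)\to{\mathcal M}(X')$ which commutes with $I$ and $Q_{t,g}$. The matrix $jf$ satisfies an estimate of the form (4.4), so that its entries lie in ${\mathcal L}(X')$ by 4.4. By (4.5) and 4.2,
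$$
j\left(\Phi(\xi_g)-\Psi'_t(\xi_g)\right)\,=\,I\left(Q_{t,g}(jf)\right)\,\longrightarrow\,0,\qquad g\in\Lambda.
\eqno(5.4)
$$
Since $j$ is weak$^*$-continuous, it annihilates $\Phi(\xi_g)-\Psi(\xi_g)$. This holds for all $j$, and therefore $\Psi\in{\mathcal K}_\Lambda$.\\
{\bf Step 2:}\\
One has ${\mathcal K}_\Lambda\cap{\mathcal K}_{\Lambda'}={\mathcal K}_{\Lambda\cup\Lambda'}$. By Step 1 and compactness some $\Psi\in{\mathcal K}$ lies in all the sets ${\mathcal K}_\Lambda$. By 2.5 it agrees with $\Phi$ on $\Omega^n$. Lemma 2.4 b) provides a primitive on $B$ of norm at most $2^{n-1}C_n\|\Phi\|$. Its restriction to $A$ satisfies (5.1).
\end{proof}

\medskip\noindent
{\bf Proof of Theorem 1.2:}
a) The dual of a $C^*$-algebra falls under (A). If $N$ is a von Neumann algebra, then $N_*$ is a closed subbimodule of $N^*$. By the fact recalled before 4.5 it is a direct summand. So $H^n(A,N_*)$ is a direct summand of $H^n(A,N^*)=0$.

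b) Here (B) holds because of the identity map of $X$. Reflexive spaces have the Radon-Nikod\'ym property.

c) Let $\tau$ be a normal tracial state on $N$. The canonical map $j_\tau:N\to L^2(N,\tau)$ is the adjoint, with respect to the bilinear trace pairing, of the bimodule map
$$
L^2(N,\tau)\,\longrightarrow\,N_*,\qquad y\,\mapsto\,\tau(\,\cdot\,y).
$$
It is thus a normal map to a reflexive bimodule. As $N$ is finite, an element $x$ with $\tau(x^*x)=0$ for all $\tau$ vanishes. So (B) holds. \hfill$\Box$

\medskip
Assertion (1.1) is the case $N=A$ of part a).

\subsection{Conclusion}

For a Banach algebra $A$ let $HC^*(A)$ be the cohomology of the complex of bounded cyclic cochains. Let $H_*(A,A)$ and $HC_*(A)$ be the Hochschild and cyclic homology groups formed with completed projective tensor powers. If $A$ has a bounded approximate identity, there is an exact Connes-Tzygan sequence \cite{Co2}, \cite{He}
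$$
\ldots\to H^{n+1}(A,A^*)\to HC^{n}(A)\overset{S}{\to}HC^{n+2}(A)\to H^{n+2}(A,A^*)\to\ldots
\eqno(5.5)
$$
in which the groups of negative degree vanish. There is an analogous exact sequence in homology.

\begin{theorem}
Let $A$ be a $C^*$-algebra.
\begin{itemize}
\item[a)] For all $k\geq 0$ one has $HC^{2k+1}(A)=0$, and
$$
S^k:\,Tr(A)\,\overset{\simeq}{\longrightarrow}\,HC^{2k}(A)
\eqno(5.6)
$$
is an isomorphism. In particular the bounded periodic cyclic cohomology of $A$ is $Tr(A)$ in even degree and zero in odd degree.
\item[b)] For $n\geq 1$ and $k\geq 0$,
$$
H_n(A,A)=0,\qquad HC_{2k}(A)\,\simeq\,A/\overline{[A,A]},\qquad HC_{2k+1}(A)=0.
\eqno(5.7)
$$
\end{itemize}
\end{theorem}

\begin{proof}
a) By (1.1) and (5.5) the operator $S:HC^n(A)\to HC^{n+2}(A)$ is bijective for $n\geq 0$, and $HC^1(A)$ embeds into $H^1(A,A^*)=0$. By definition $HC^0(A)=Tr(A)$.

b) The Hochschild cochain complex with coefficients in $A^*$ is the dual of the Hochschild chain complex. By (1.1) all its differentials have closed range. By the closed range theorem the same is true for the chain complex. The Hahn-Banach theorem then identifies the dual of $H_n(A,A)$ with $H^n(A,A^*)$. Hence $H_n(A,A)=0$ for $n\geq 1$, and $H_0(A,A)=A/\overline{[A,A]}$. The remaining assertions follow from the Connes-Tzygan sequence in homology.
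\end{proof}

This completes the proof of Theorem 1.1. We record a consequence for group algebras. An $n$-cocycle $c:\Gamma^n\to{\mathbb C}$ on a discrete group $\Gamma$ defines a Hochschild cocycle on ${\mathbb C}\Gamma$ by
$$
\varphi_c(g_1,\ldots,g_n)(g_0)\,=\,\begin{cases}
c(g_1,\ldots,g_n) & \text{if }g_0g_1\ldots g_n=1,\\
0 & \text{otherwise.}
\end{cases}
\eqno(5.8)
$$
It extends to $\ell^1(\Gamma)$ whenever $c$ is bounded.

\begin{cor}
Let $n\geq 1$. If $\varphi_c$ is bounded for the norm of the maximal or of the reduced group $C^*$-algebra, then $c$ is the coboundary of a bounded group cochain.
\end{cor}

\begin{proof}
By (1.1) one has $\varphi_c=\delta\psi$ for a bounded cochain $\psi$. The function
$$
c'(g_1,\ldots,g_{n-1})\,=\,\psi(g_1,\ldots,g_{n-1})\left((g_1\ldots g_{n-1})^{-1}\right)
$$
is bounded. Evaluating $\varphi_c=\delta\psi$ on tuples with $g_0g_1\ldots g_n=1$ shows that $c$ is its coboundary.
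\end{proof}

\begin{remark}
Two related questions are not answered here. The constants in (5.1) do not depend on $A$, but they grow faster than exponentially with $n$. Our results therefore do not determine the entire cyclic cohomology of a $C^*$-algebra. Nor does the argument apply to the coefficients ${\mathcal B}(H)$ in general, because we have no substitute for 4.4 or 4.5 in that case.
\end{remark}

\begin{thebibliography}{BGM}

\bibitem[BGM]{BGM} {\sc U.~Bader, T.~Gelander, N.~Monod,} A fixed point theorem for $L^1$ spaces, Invent. Math. 189 (2012), 143-148

\bibitem[BM]{BM} {\sc M.~Burger, N.~Monod,} Continuous bounded cohomology and applications to rigidity theory, Geom. Funct. Anal. 12 (2002), 219-280

\bibitem[Co1]{Co1} {\sc A.~Connes,} On the cohomology of operator algebras, J. Funct. Anal. 28 (1978), 248-253

\bibitem[Co2]{Co2} {\sc A.~Connes,} Non-commutative differential geometry, Publ. Math. IHES 62 (1985)

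\bibitem[CQ]{CQ} {\sc J.~Cuntz, D.~Quillen,} Algebra extensions and nonsingularity, J. Amer. Math. Soc. 8 (1995), 251-289

\bibitem[CS]{CS} {\sc E.~Christensen, A.~M.~Sinclair,} On the vanishing of $H^n(A,A^*)$ for certain $C^*$-algebras, Pacific J. Math. 137 (1989), 55-63

\bibitem[DP]{DP} {\sc S.~Das, J.~Peterson,} Poisson boundaries of II$_1$ factors, Compos. Math. 158 (2022), 1746-1776

\bibitem[DU]{DU} {\sc J.~Diestel, J.~J.~Uhl,} Vector measures, Math. Surveys 15, Amer. Math. Soc. (1977)

\bibitem[Ha]{Ha} {\sc U.~Haagerup,} All nuclear $C^*$-algebras are amenable, Invent. Math. 74 (1983), 305-319

\bibitem[He]{He} {\sc A.~Ya.~Helemskii,} Banach cyclic (co)homology and the Connes-Tzygan exact sequence, J. London Math. Soc. 46 (1992), 449-462

\bibitem[Ka]{Ka} {\sc V.~Kaimanovich,} Double ergodicity of the Poisson boundary and applications to bounded cohomology, Geom. Funct. Anal. 13 (2003), 852-861

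\bibitem[LQ]{LQ} {\sc J.-L.~Loday, D.~Quillen,} Cyclic homology and the Lie algebra homology of matrices, Comment. Math. Helv. 59 (1984), 565-591

\bibitem[OA]{OA} {\sc OpenAI,} Collection of mathematical preprints, github.com/openai/math (2026)

\bibitem[Pu1]{Pu1} {\sc M.~Puschnigg,} Periodic cyclic homology of crossed products, Proc. Symp. Pure Math. 105 (2023), 435-455

\bibitem[Pu2]{Pu2} {\sc M.~Puschnigg,} Local cyclic homology of group Banach algebras of ``non-positively curved'' discrete groups, arXiv preprint (June 2023)

\bibitem[SS]{SS} {\sc A.~M.~Sinclair, R.~R.~Smith,} Hochschild cohomology of von Neumann algebras, London Math. Soc. Lecture Notes 203, Cambridge Univ. Press (1995)

\bibitem[Ta]{Ta} {\sc M.~Takesaki,} Theory of operator algebras I, Springer (1979)

\end{thebibliography}
\end{document}
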